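\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ee}{\mathrm e}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\wV}{\widetilde V}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{hypo}[theo]{Assumption}
\newtheorem{Rq}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A finite-time fundamental gap theorem]{A finite-time fundamental gap theorem for moving convex domains via a four-point inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet heat equation with a convex potential in a convex domain, both of which may depend on time. We prove that it forgets its initial condition at least as fast as the free equation in an interval with the same diameter. The comparison holds at every finite time and in every dimension, both in Hilbert's projective metric and in total variation, and it is optimal. It follows from a four-point inequality for two different solutions, which is preserved by the heat flow. We first deduce the optimal rate $3\pi^2/D^2$ of exponential separation for non-autonomous equations in domains of diameter $D$, with explicit universal constants. We then obtain a sharp gap between Floquet multipliers and the worst-case speed of convergence to quasi-stationarity. The fundamental gap theorem of Andrews and Clutterbuck is recovered in the long-time limit. Finally we treat growing domains.
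\end{abstract}

\keywords{Fundamental gap; non-autonomous parabolic equations; exponential separation; Birkhoff contraction; quasi-stationary distributions; reflection coupling}
\subjclass[2020]{Primary 35K08, 35B40; Secondary 35P15, 47B65, 60J65}

\maketitle
\tableofcontents

\section{Introduction}

Two positive solutions of the linear parabolic problem
\begin{equation}\label{eq:pde}
\partial_t u=\Delta u-V(t,x)u\quad\text{in }\Omega_t\subset\R^n,\qquad u=0\quad\text{on }\partial\Omega_t,
\end{equation}
typically become proportional as time goes on. In this paper we determine the worst possible speed of this loss of memory when the sets $\Omega_t$ and the functions $V(t,\cdot)$ are convex.

When nothing depends on time, the asymptotic rate is the difference of the first two Dirichlet eigenvalues of $-\Delta+V$. Andrews and Clutterbuck \cite{AC} proved the fundamental gap conjecture, which goes back to van den Berg \cite{vdB}: in a convex domain of diameter $D$,
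\begin{equation}\label{eq:gap}
\lambda_2-\lambda_1\geq 3\pi^2/D^2,
\end{equation}
the right-hand side being the gap of an interval of length $D$. This leaves two questions. Is the interval already the slowest configuration at each finite time? Does it remain so when the domain and the potential vary in time, and there are no eigenvalues to compare? We have not seen these questions recorded as a formal conjecture, and we know of no answer in the literature.

We answer both positively. Let $K_{s,t}(x,y)$ be the fundamental solution of \eqref{eq:pde}, and let $k_{s,t}$ be the free Dirichlet kernel of the centred interval whose length at time $t$ is the diameter of $\Omega_t$. Our main estimate reads
\begin{equation}\label{eq:intro}
\frac{K_{s,t}(x,y)\,K_{s,t}(x',y')}{K_{s,t}(x',y)\,K_{s,t}(x,y')}\leq\bigg(\frac{k_{s,t}(a,b)}{k_{s,t}(-a,b)}\bigg)^2,\qquad a=\frac{|x-x'|}2,\quad b=\frac{|y-y'|}2 .
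\end{equation}
It is an equality for the interval and symmetric points. The supremum of the left-hand side determines the contraction ratio of the semigroup in Hilbert's projective metric \cite{Birkhoff,Hopf}. Section~\ref{sec:appl} develops the consequences in three settings.

\paragraph{\it Bounded diameter}
If $\diam\Omega_t\leq D$ for all $t$, the contraction ratio between times $s$ and $t$ is at most
\[
\Theta(r)=\frac{\sum_{j\ \mathrm{even}}j^2\ee^{-\pi^2j^2r}}{\sum_{j\ \mathrm{odd}}j^2\ee^{-\pi^2j^2r}}\leq4\,\ee^{-3\pi^2r},\qquad r=\frac{t-s}{D^2},
\]
and this value is optimal for every $r$ and every $n$. We also find the optimal bound in total variation. It follows that
\[
K_{s,t}(x,y)=h_s(x)\,\varphi_t(y)\,\big(1+\mathcal O(\ee^{-3\pi^2r})\big)\qquad\text{as }r\to\infty,
\]
uniformly up to the boundary. The implied constant depends neither on the dimension, nor on the size of $V$, nor on the shape or the motion of the domain.

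\paragraph{\it Periodic and homogeneous semigroups}
For $T$-periodic data, every non-principal Floquet multiplier is smaller than the principal one by a factor at least $\ee^{3\pi^2T/D^2}$. For time-independent data we obtain a universal form of intrinsic ultracontractivity and another proof of \eqref{eq:gap}.

\paragraph{\it Growing domains}
If $\diam\Omega_t\leq D(t)$ with $D$ smooth and concave, the bound $\Theta(r)$ holds with $r=\int_s^tD(\tau)^{-2}d\tau$.

\medskip
For non-autonomous equations, loss of memory is known as exponential separation, and $h_s,\varphi_t$ describe the principal Floquet bundle; see \cite{PT,HPS,MS} and, for recent developments, \cite{LLW}. The rates in that theory come from compactness or from Harnack inequalities, and they depend on the regularity of the domain and on the size of the coefficients. In the autonomous case, uniform convergence of the normalized kernel goes back to Davies and Simon \cite{DS}, and it was studied for convex domains by Smits \cite{Smits}. Non-sharp dimension-free bounds can be derived from log-concavity \cite{BL} and Wang's Harnack inequality \cite{Wang}. Sharp comparisons with the interval at finite times were proved by Davis \cite{Davis} and by Ba\~nuelos and M\'endez-Hern\'andez \cite{BM}, for planar domains with a reflection symmetry. Recent refinements of \eqref{eq:gap}, such as \cite{ABF,Inf}, concern the eigenvalues.

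The closest work is \cite{AC}, see also \cite{Andrews}. Its central estimate is a sharp modulus of concavity for the logarithm of \emph{one} solution. Versions based on reflection coupling are given in \cite{GLL,Conforti}. That estimate is parabolic, and it is what we need for the total variation bound. It does not yield \eqref{eq:intro}, because the model solution $k_{s,t}(\cdot,b)$ is not even, and the equation for the logarithm of a ratio involves both solutions.

Our new ingredient is an inequality which ties \emph{two} solutions $u,v$ to one profile $m$ on the line. Along any line, and for $|\zeta|\leq z$, it states that
\[
\frac{u(\sigma+ze)\,v(\sigma-ze)}{m(z)^2}\leq\frac{u(\sigma+\zeta e)\,v(\sigma-\zeta e)}{m(\zeta)^2}.
\]
It is plainly stable under multiplication of $u$ and $v$ by a log-concave weight. We show that, once extended to $\zeta<-z$, it is also stable under the free heat flow. The proof combines the stochastic control approach to Pr\'ekopa--Leindler inequalities \cite{Borell,Lehec}, reflection coupling \cite{LR}, and an exchange of two paths in the spirit of the four functions theorem \cite{AD}. The boundary only enters through the weights, so that no regularity of the domain is needed.

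Section~\ref{sect:main} contains the general comparison theorem and its proof, and Section~\ref{sec:appl} the applications. Two standard arguments are deferred to the appendices.

\section{General statement and proof}\label{sect:main}

\subsection{Preliminaries on domains and kernels}

We write $g_t(x)=(4\pi t)^{-n/2}\ee^{-|x|^2/4t}$ and $G_tf=g_t*f$, in any dimension $n\geq1$, with $G_0f=f$. For probability measures we use $\dtv(\mu,\mu')=\sup_A|\mu(A)-\mu'(A)|$, which is half the $L^1$ distance between densities. Time runs over an interval $J$.

\begin{hypo}\label{as:data}
The sets $\Omega_t\subset\R^n$ are nonempty and convex, and $\Q=\{(t,x):t\in J,\ x\in\Omega_t\}$ is open in $J\times\R^n$. The function $V:\Q\to\R$ is Borel, locally bounded and continuous in $x$. It is bounded from below on $\Q\cap([s,t]\times\R^n)$ for all $s<t$ in $J$.
\end{hypo}

For $s<t$ we define the kernel by the Feynman--Kac formula
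\begin{equation}\label{eq:FK}
K_{s,t}(x,y)=g_{t-s}(x-y)\,\E\Big[\ee^{-\int_s^tV(\tau,Z_\tau)d\tau}\,;\ Z_\tau\in\Omega_\tau\ \text{for all }\tau\in[s,t]\Big],
\end{equation}
where $Z$ is the bridge from $(s,x)$ to $(t,y)$ of the Brownian motion with generator $\Delta$. For smooth data this is the fundamental solution of \eqref{eq:pde}. The kernel is bounded by a multiple of $g_{t-s}(x-y)$ and satisfies the Chapman--Kolmogorov equation. It is positive on $\Omega_s\times\Omega_t$ (see Appendix~\ref{app:kernel}) and zero elsewhere. We set
\[
M_{s,t}f(x)=\int K_{s,t}(x,y)f(y)\,dy,\qquad \mu M_{s,t}(y)=\int\mu(dx)K_{s,t}(x,y),
\]
and we identify a measure with its density. For a nonzero finite positive measure $\mu$ on $\Omega_s$, the normalized solution is the probability measure
\[
\Pi_{s,t}(\mu)=\frac{\mu M_{s,t}}{\mu M_{s,t}\1}.
\]
When $V\geq0$, it is the law at time $t$ of a Brownian motion killed at rate $V$ and at the boundary, conditioned on survival.

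\subsection{One-dimensional models}

Let $D:J\to(0,\infty]$ be lower semicontinuous and $I_t=(-D(t)/2,D(t)/2)$. Let $\wV(t,z)$ be even in $z$ and such that $(I_t,\wV)$ satisfies Assumption~\ref{as:data} in dimension one. We denote its kernel by $k_{s,t}$, so that $k_{s,t}(-a,-b)=k_{s,t}(a,b)$.

\begin{defi}[Admissible model]\label{def:model}
The pair $(D,\wV)$ is an admissible model for $(\Omega_t,V)$ if for all $t\in J$
\begin{equation}\label{A1}\tag{A1}
\diam\Omega_t\leq D(t),
\end{equation}
and if for all $t\in J$, $\sigma\in\Omega_t$ and all unit vectors $e$,
\begin{equation}\label{A2}\tag{A2}
z\mapsto V(t,\sigma+ze)+V(t,\sigma-ze)-2\wV(t,z)\quad\text{is nondecreasing}
\end{equation}
on $\{z\geq0:\sigma\pm ze\in\Omega_t\}$.
\end{defi}

Condition \eqref{A2} is the integrated form of the modulus of convexity of \cite{AC}. If $V(t,\cdot)$ is convex it holds with $\wV=0$, and this is the case used in Section~\ref{sec:appl}. Other choices of $\wV$ cover uniformly convex and semiconvex potentials.

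We measure the memory of the model by
\[
\theta_{s,t}=\sup_{\substack{a\in I_s,\ b\in I_t\\ a,b\geq0}}\frac{k_{s,t}(a,b)-k_{s,t}(-a,b)}{k_{s,t}(a,b)+k_{s,t}(-a,b)}\in[0,1],\qquad R_{s,t}=\Big(\frac{1+\theta_{s,t}}{1-\theta_{s,t}}\Big)^2 .
\]

\subsection{General result}

\begin{theo}\label{th:main}
Let $(\Omega_t,V)$ satisfy Assumption~\ref{as:data} and let $(D,\wV)$ be an admissible model. Fix $s<t$ and write $K=K_{s,t}$, $k=k_{s,t}$. Let $x=\sigma+ae$ and $x'=\sigma-ae$ belong to $\Omega_s$, with $a\geq0$ and $|e|=1$.

(i) For all $y,y'\in\Omega_t$ and $|\zeta|\leq a$, with $b=|y-y'|/2$,
\begin{equation}\label{eq:four}
\frac{K(\sigma+ae,y)\,K(\sigma-ae,y')}{k(a,b)^2}\leq\frac{K(\sigma+\zeta e,y)\,K(\sigma-\zeta e,y')}{k(\zeta,b)^2}.
\end{equation}
In particular, $\zeta=-a$ gives the inequality \eqref{eq:intro}.

(ii) Denoting by $\widetilde\Pi_{s,t}$ the normalized solutions of the model,
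\begin{equation}\label{eq:TV}
\dtv\big(\Pi_{s,t}(\delta_x),\Pi_{s,t}(\delta_{x'})\big)\leq\dtv\big(\widetilde\Pi_{s,t}(\delta_a),\widetilde\Pi_{s,t}(\delta_{-a})\big).
\end{equation}
\end{theo}

For $y=y'$, inequality \eqref{eq:four} is a log-concavity estimate of the type proved in \cite{AC}. The case $y\neq y'$ is the new one. It gives access to the classical estimates of Birkhoff and Hopf, which we use in the following form.

\begin{coro}\label{cor:birk}
In the setting of Theorem~\ref{th:main}, assume that $\theta_{s,t}<1$. For all nonzero positive measures $\mu,\mu'$ on $\Omega_s$ and all nonnegative Borel functions $f,f'$ on $\Omega_t$,
\begin{equation}\label{eq:birk}
(\mu M_{s,t}f)(\mu'M_{s,t}f')\leq R_{s,t}\,(\mu'M_{s,t}f)(\mu M_{s,t}f').
\end{equation}
If $\mu M_{s,t}f$ and $\mu'M_{s,t}f$ are positive and finite, then
\begin{equation}\label{eq:hopf}
\dtv\bigg(\frac{f\cdot\mu M_{s,t}}{\mu M_{s,t}f},\frac{f\cdot\mu'M_{s,t}}{\mu'M_{s,t}f}\bigg)\leq\theta_{s,t}.
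\end{equation}
\end{coro}

\subsection{Proof of Theorem \ref{th:main}}

For real numbers $z\geq0$ and $\zeta\leq z$ we put
\begin{equation}\label{eq:fold}
\hat z=\max(\zeta,-z)=-z+(z+\zeta)_+,\qquad\hat\zeta=\max(z,-\zeta)=-\zeta+(z+\zeta)_+ .
\end{equation}
Thus $(\hat z,\hat\zeta)=(\zeta,z)$ if $|\zeta|\leq z$, and $(\hat z,\hat\zeta)=(-z,-\zeta)$ if $\zeta<-z$. In both cases $|\hat z|\leq z$ and $\hat z^2+\hat\zeta^2=z^2+\zeta^2$.

\begin{defi}[Domination]\label{def:dom}
Let $u,v$ on $\R^n$ and $m$ on $\R$ be bounded, continuous and nonnegative. We write $(u,v)\prec m$ if $m(-r)\leq m(r)$ for all $r\geq0$, and if
\begin{equation}\label{eq:dom}
u(\sigma+ze)\,v(\sigma-ze)\,m(\zeta)^2\leq u(\sigma+\hat ze)\,v(\sigma-\hat ze)\,m(\hat\zeta)^2
\end{equation}
for all $\sigma\in\R^n$, $|e|=1$, $z\geq0$ and $\zeta\leq z$.
\end{defi}

We begin with two elementary properties.

\begin{lem}\label{lem:elem}
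(i) If $(u,v)\prec m$ and $(u',v')\prec m'$, then $(uu',vv')\prec mm'$.

(ii) If $\delta>0$ and $b=|y-y'|/2$, then $\big(g_\delta(\cdot-y),g_\delta(\cdot-y')\big)\prec g_\delta(\cdot-b)$.
\end{lem}

\begin{proof}
For (i), multiply the inequalities. For (ii), let $c=e\cdot(y-y')/2\leq b$. Up to a term which does not depend on $z$, we have $|\sigma+ze-y|^2+|\sigma-ze-y'|^2=2z^2-4cz$. Since $\hat z^2+\hat\zeta^2=z^2+\zeta^2$, inequality \eqref{eq:dom} reduces to $c(z-\hat z)\leq b(\hat\zeta-\zeta)$. This holds because $0\leq z-\hat z\leq z-\zeta\leq\hat\zeta-\zeta$. The condition on $m$ follows from $b\geq0$.
\end{proof}

The next statement is a stopped version of the variational formula of \cite{BD,Borell,Lehec}. Its proof is recalled in Appendix~\ref{app:control}.

\begin{lem}\label{lem:control}
Let $h\not\equiv0$ be bounded, continuous and nonnegative on $\R^d$, let $T>0$ and $h_s=G_{T-s}h$. Let $\tau\leq T$ be the increasing limit of stopping times smaller than $\tau$. Let $\xi$ be a continuous adapted process on $[0,\tau)$, with $\xi_0$ deterministic and
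\[
d\xi_s=\sqrt2\,dN_s+\alpha_s\,ds,
\]
where $N$ is a standard Brownian motion.

(i) If $\E\int_0^\tau|\alpha_s|^2ds<\infty$, then $\xi$ has a limit $\xi_\tau$ at time $\tau$, and
\[
\E\log h_\tau(\xi_\tau)-\frac14\,\E\int_0^\tau|\alpha_s|^2ds\leq\log h_0(\xi_0).
\]

(ii) If $\alpha_s=2\nabla\log h_s(\xi_s)$, then $\E\int_0^\tau|\alpha_s|^2ds<\infty$ and equality holds in (i).
\end{lem}

We now come to the main step.

\begin{lem}[The heat flow preserves domination]\label{lem:heat}
If $(u,v)\prec m$, then $(G_Tu,G_Tv)\prec G_Tm$ for all $T>0$.
\end{lem}

\begin{proof}
For $r\geq0$ and $t>0$,
\begin{equation}\label{eq:sym}
G_tm(r)-G_tm(-r)=\int_0^\infty\big(g_t(r-p)-g_t(r+p)\big)\big(m(p)-m(-p)\big)\,dp\geq0 .
\end{equation}
It remains to prove \eqref{eq:dom}. We may assume that none of $u,v,m$ is identically zero, since otherwise both sides vanish. The functions $u_s=G_{T-s}u$, $v_s=G_{T-s}v$ and $m_s=G_{T-s}m$ are then smooth and positive for $s<T$.

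We first note that, for any $s\leq T$, inequality \eqref{eq:dom} holds for $(u_s,v_s,m_s)$ in the three cases
\begin{equation}\label{eq:cases}
s=T,\qquad\zeta=z,\qquad z=0 .
\end{equation}
The first case is the hypothesis, and the second is an identity. In the third one, $\hat z=0$ and $\hat\zeta=-\zeta\geq0$, so that \eqref{eq:sym} applies. We therefore fix $\sigma_0$, $e_0$, $z_0>0$ and $\zeta_0<z_0$.

\smallskip
\emph{Step 1: three optimal paths.}
Let $B$ be a standard Brownian motion in $\R^n$. For points $X\neq Y$ we write $X=\sigma+ze$ and $Y=\sigma-ze$, with $z>0$ and $|e|=1$. Consider the system
\begin{equation}\label{eq:sde}
\begin{aligned}
dX&=\sqrt2\,dB+A\,ds,& A&=2\nabla\log u_s(X),\\
dY&=\sqrt2\,d\bar B+A'\,ds,\qquad& A'&=2\nabla\log v_s(Y),\\
d\zeta&=-\sqrt2\,d\beta+C\,ds,& C&=2(\log m_s)'(\zeta),
\end{aligned}
\end{equation}
where $d\beta=e\cdot dB$ and $d\bar B=dB-2e\,d\beta$. It is started from $(\sigma_0+z_0e_0,\sigma_0-z_0e_0,\zeta_0)$. The coefficients are smooth on the set $\{s<T,\ X\neq Y,\ \zeta<z\}$, so there is a unique solution up to the first time $\tau\leq T$ at which it has left every compact subset of this set. We extend $e$ after $\tau$ by a fixed unit vector. Then $\beta$ and $\bar B$ are standard Brownian motions by L\'evy's theorem.

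By Lemma~\ref{lem:control}, the three processes have limits at time $\tau$, and
\begin{multline}\label{eq:opt}
\log\big[u_0(X_0)v_0(Y_0)m_0(\zeta_0)^2\big]\\
=\E\log\big[u_\tau(X_\tau)v_\tau(Y_\tau)m_\tau(\zeta_\tau)^2\big]-\frac14\,\E\int_0^\tau\big(|A|^2+|A'|^2+2C^2\big)ds,
\end{multline}
all terms being finite. By the definition of $\tau$, one of the cases \eqref{eq:cases} occurs at time $\tau$.

\smallskip
\emph{Step 2: three competing paths.}
Let $p=(A+A')/2$, $q=(A-A')/2$ and $q^\perp=q-(e\cdot q)e$. Before time $\tau$,
\[
d\sigma=\sqrt2\,(dB-e\,d\beta)+p\,ds,\qquad d(ze)=\sqrt2\,e\,d\beta+q\,ds .
\]
The noise acting on $ze$ is radial. Along a ray the norm is affine and the direction is constant, so It\^o's formula has no second-order term and gives
\begin{equation}\label{eq:ze}
dz=\sqrt2\,d\beta+(e\cdot q)\,ds,\qquad de=\frac{q^\perp}z\,ds .
\end{equation}
The noises in $z$ and $\zeta$ are opposite. Hence $z+\zeta$ is continuously differentiable, and $(z+\zeta)_+$ is absolutely continuous with derivative $\1_{\{z+\zeta>0\}}(e\cdot q+C)$. In particular no local time appears in \eqref{eq:fold}, and
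\[
d\hat z=-\sqrt2\,d\beta+\eta\,ds,\qquad d\hat\zeta=\sqrt2\,d\beta+\eta'\,ds,\qquad
(\eta,\eta')=\begin{cases}(C,\ e\cdot q)&\text{if }z+\zeta>0,\\(-e\cdot q,\,-C)&\text{otherwise.}\end{cases}
\]
Define $\hat X=\sigma+\hat ze$, $\hat Y=\sigma-\hat ze$ and $\hat q=\eta e+(\hat z/z)q^\perp$. Since $e$ has finite variation on compact subsets of $[0,\tau)$,
\[
d\hat X=\sqrt2\,d\bar B+(p+\hat q)\,ds,\qquad d\hat Y=\sqrt2\,dB+(p-\hat q)\,ds .
\]
Using $|\hat z|\leq z$ and $\eta^2+\eta'^2=(e\cdot q)^2+C^2$, we obtain
\begin{equation}\label{eq:cost}
\begin{aligned}
|p+\hat q|^2+|p-\hat q|^2+2\eta'^2&=2|p|^2+2(\hat z/z)^2|q^\perp|^2+2\eta^2+2\eta'^2\\
&\leq2|p|^2+2|q|^2+2C^2=|A|^2+|A'|^2+2C^2 .
\end{aligned}
\end{equation}

\smallskip
\emph{Step 3: comparison.}
By \eqref{eq:cost}, Lemma~\ref{lem:control} (i) applies to $\hat X$, $\hat Y$ and $\hat\zeta$. If $z_\tau>0$, then $e$ has a limit at time $\tau$. If $z_\tau=0$, the four points $X_\tau,Y_\tau,\hat X_\tau,\hat Y_\tau$ coincide. In both situations, \eqref{eq:cases} gives
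\[
u_\tau(X_\tau)v_\tau(Y_\tau)m_\tau(\zeta_\tau)^2\leq u_\tau(\hat X_\tau)v_\tau(\hat Y_\tau)m_\tau(\hat\zeta_\tau)^2 .
\]
We insert this bound and \eqref{eq:cost} in \eqref{eq:opt}, and we apply Lemma~\ref{lem:control} (i) three times. This yields
\[
u_0(X_0)v_0(Y_0)m_0(\zeta_0)^2\leq u_0(\hat X_0)v_0(\hat Y_0)m_0(\hat\zeta_0)^2,
\]
which is \eqref{eq:dom} for $(G_Tu,G_Tv,G_Tm)$.
\end{proof}

For the total variation bound we need a linear companion of Lemma~\ref{lem:heat}. It is the modulus of continuity estimate of \cite{AC}, in the coupling form of \cite{GLL}. We say that $F\in C_b(\R)$ is a \emph{modulus} for $f\in C_b(\R^n)$ if $F$ is odd and nondecreasing, and $f(x)-f(x')\leq2F(|x-x'|/2)$ for all $x,x'$.

\begin{lem}\label{lem:osc}
Let $(h,h)\prec m$, with $m$ even and $h,m\not\equiv0$. If $F$ is a modulus for $f$, then $G_T(mF)/G_Tm$ is a modulus for $G_T(hf)/G_Th$.
\end{lem}

\begin{proof}
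For $s<T$, put $h_s=G_{T-s}h$, $m_s=G_{T-s}m$, $f_s=G_{T-s}(hf)/h_s$ and $F_s=G_{T-s}(mF)/m_s$. The function $F_s$ is odd. Its derivative at $z$ is a positive multiple of the covariance of $F(p)$ and $p$ under the law proportional to $m(p)g_{T-s}(z-p)dp$. Hence $F_s$ is nondecreasing.

By Lemma~\ref{lem:heat}, $z\mapsto h_s(\sigma+ze)h_s(\sigma-ze)/m_s(z)^2$ is nonincreasing on $[0,\infty)$, that is
\begin{equation}\label{eq:modulus}
e\cdot\big(\nabla\log h_s(\sigma+ze)-\nabla\log h_s(\sigma-ze)\big)\leq2(\log m_s)'(z).
\end{equation}
Let $X,Y$ solve the first two equations of \eqref{eq:sde} with $u=v=h$ and $X_0\neq Y_0$. This time let
\[
d\zeta=\sqrt2\,d\beta+2(\log m_s)'(\zeta)\,ds,\qquad\zeta_0=z_0,
\]
and let $\tau$ be the lifetime of the solution in $\{s<T,\ X\neq Y\}$. By \eqref{eq:ze} and \eqref{eq:modulus}, $z-\zeta$ is differentiable, with derivative at most $2(\log m_s)'(z)-2(\log m_s)'(\zeta)$. Gr\"onwall's lemma gives $z\leq\zeta$ on $[0,\tau)$.

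We have $\partial_sf_s+\Delta f_s+2\nabla\log h_s\cdot\nabla f_s=0$, and similarly for $F_s$. So $f_s(X_s)$, $f_s(Y_s)$ and $F_s(\zeta_s)$ are bounded local martingales on $[0,\tau)$. By Lemma~\ref{lem:control} (ii), the three paths have limits at $\tau$, and on $\{\tau=T\}$ the numbers $h(X_T)$, $h(Y_T)$, $m(\zeta_T)$ are almost surely positive. On this event,
\[
\lim_{s\uparrow\tau}\big(f_s(X_s)-f_s(Y_s)-2F_s(\zeta_s)\big)=f(X_T)-f(Y_T)-2F(\zeta_T)\leq0 .
\]
On $\{\tau<T\}$ we have $X_\tau=Y_\tau$ and $\zeta_\tau\geq0$, so the limit is again nonpositive. Taking expectations gives $f_0(X_0)-f_0(Y_0)\leq2F_0(z_0)$.
\end{proof}

We can now prove the general result by alternating heat flow and multiplication.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $N$ be large, $\delta=(t-s)/N$, $\varepsilon=\delta^{1/4}$, $t_j=s+j\delta$ and $J_j=[t_j,t_{j+1}]$. For $0\leq j<N$ define
\[
\rho_j(x)=1\wedge\inf_{\tau\in J_j}\dist(x,\R^n\setminus\Omega_\tau),\qquad\widetilde\rho_j(z)=1\wedge\inf_{\tau\in J_j}\big(D(\tau)/2-|z|\big)_+ .
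\]
With $\chi(r)=1\wedge r_+$, we introduce the weights
\[
w_j(x)=\chi\Big(\frac{\rho_j(x)}\varepsilon-2\Big)\ee^{-\int_{J_j}V(\tau,x)d\tau},\qquad
\widetilde w_j(z)=\chi\Big(\frac{\widetilde\rho_j(z)}\varepsilon-1\Big)\ee^{-\int_{J_j}\wV(\tau,z)d\tau},
\]
which are zero by convention where the cutoff vanishes. They are bounded and continuous by Assumption~\ref{as:data}, and $\widetilde w_j$ is even.

We claim that $(w_j,w_j)\prec\widetilde w_j$. For $\zeta<-z$, inequality \eqref{eq:dom} is an identity. Let $|\zeta|\leq z$. We may assume that $w_j(\sigma\pm ze)>0$, so that $\rho_j(\sigma\pm ze)>2\varepsilon$. By \eqref{A1}, this implies $\widetilde\rho_j(\zeta)\geq\widetilde\rho_j(z)>2\varepsilon$. The cutoff in $\widetilde w_j$ is therefore equal to $1$ at $z$ and at $\zeta$. The distance to the complement of a convex set is concave on that set, so the cutoff in $w_j$ is positive and concave on the segment $[\sigma-ze,\sigma+ze]$. The product of its values at $\sigma\pm ze$ is thus at most the product at $\sigma\pm\zeta e$. The exponential factors satisfy \eqref{eq:dom} by \eqref{A2}, and the claim follows.

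Let $K^N$ be the kernel of the operator $w_0G_\delta w_1G_\delta\cdots w_{N-1}G_\delta$, and define $k^N$ in the same way with the weights $\widetilde w_j$. We check in Appendix~\ref{app:kernel} that
\begin{equation}\label{eq:conv}
K^N\to K\quad\text{and}\quad k^N\to k\quad\text{pointwise as }N\to\infty,
\end{equation}
with Gaussian upper bounds which do not depend on $N$.

\emph{Proof of (i).} We start from Lemma~\ref{lem:elem} (ii), and we apply alternately Lemma~\ref{lem:elem} (i) and Lemma~\ref{lem:heat}. This gives
\[
\big(K^N(\cdot,y),K^N(\cdot,y')\big)\prec k^N(\cdot,b).
\]
Writing \eqref{eq:dom} with $z=a$ and letting $N\to\infty$, we obtain \eqref{eq:four}.

\emph{Proof of (ii).} Let $f$ be $L$-Lipschitz with $|f|\leq1$. Then $F(z)=\operatorname{sgn}(z)(1\wedge L|z|)$ is a modulus for $f$. Set $h_N=1$, $m_N=1$, $f_N=f$, $F_N=F$, and for $j<N$
\[
h_j=w_jG_\delta h_{j+1},\quad m_j=\widetilde w_jG_\delta m_{j+1},\quad f_j=\frac{G_\delta(h_{j+1}f_{j+1})}{G_\delta h_{j+1}},\quad F_j=\frac{G_\delta(m_{j+1}F_{j+1})}{G_\delta m_{j+1}}.
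\]
For large $N$, \eqref{eq:conv} shows that $h_0(x)$, $h_0(x')$ and $m_0(a)$ are positive, so no $h_j$ or $m_j$ is identically zero. By induction, $(h_j,h_j)\prec m_j$, the function $m_j$ is even, and $F_j$ is a modulus for $f_j$ by Lemma~\ref{lem:osc}. Moreover $h_0f_0=K^Nf$ and $m_0F_0=k^NF$. In the limit we get
\[
\Pi_{s,t}(\delta_x)(f)-\Pi_{s,t}(\delta_{x'})(f)\leq2\,\widetilde\Pi_{s,t}(\delta_a)(F)=\widetilde\Pi_{s,t}(\delta_a)(F)-\widetilde\Pi_{s,t}(\delta_{-a})(F).
\]
Since $|F|\leq1$, the supremum over $f$ gives \eqref{eq:TV}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:birk}]
Write $R=R_{s,t}$. By \eqref{eq:intro}, $K(x,y)K(x',y')\leq R\,K(x',y)K(x,y')$, and \eqref{eq:birk} follows by integration. The same inequality shows that the ratio $\varrho$ of the two densities in \eqref{eq:hopf} takes its values in an interval $[c,cR]$, with $c\leq1\leq cR$. We may assume $R>1$. The convex function $(\varrho-1)_+$ lies below its chord on this interval, and $\varrho$ has mean one under the second measure. The distance in \eqref{eq:hopf} is thus at most
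\[
\frac{(cR-1)(1-c)}{c(R-1)}\leq\frac{\sqrt R-1}{\sqrt R+1}=\theta_{s,t}.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:appl}

In this section Assumption~\ref{as:data} holds and $V(t,\cdot)$ is convex for every $t$, so that we can take $\wV=0$. We start with domains of bounded diameter, where the model is explicit. We then specialize to periodic and homogeneous data, and we end with growing domains.

\subsection{Domains of bounded diameter and exponential separation}

\subsubsection{Statements}
For $r>0$ and $\omega=\ee^{-\pi^2r}$, define
\[
\Theta(r)=\frac{\sum_{j\ \mathrm{even}}j^2\omega^{j^2}}{\sum_{j\ \mathrm{odd}}j^2\omega^{j^2}},\qquad
\Theta_1(r)=\frac{2\sum_{j\ \mathrm{odd}}\omega^{4j^2}}{\sum_{j\ \mathrm{odd}}\omega^{j^2}},\qquad
R(r)=\Big(\frac{1+\Theta(r)}{1-\Theta(r)}\Big)^2,
\]
where the sums run over positive integers. Comparing the series term by term gives
\[
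\Theta(r)\leq4\,\ee^{-3\pi^2r},\qquad\Theta_1(r)\leq2\,\ee^{-3\pi^2r},
\]
and both bounds are equivalents as $r\to\infty$. Moreover $\Theta(r)<1$ for every $r$. Indeed, Gauss's identity $\sum_{j\in\mathbb Z}(-1)^j\omega^{j^2}=\prod_{j\geq1}\frac{1-\omega^j}{1+\omega^j}$ shows that the left-hand side has a negative derivative in $\omega$.

\begin{theo}\label{th:bounded}
Assume that $\diam\Omega_\tau\leq D$ for $\tau\in[s,t]$, and let $r=(t-s)/D^2$.

(i) For all $x,x'\in\Omega_s$ and $y,y'\in\Omega_t$,
\[
K_{s,t}(x,y)K_{s,t}(x',y')\leq R(r)\,K_{s,t}(x',y)K_{s,t}(x,y'),
\]
and Corollary~\ref{cor:birk} holds with $\theta_{s,t}=\Theta(r)$.

(ii) For all nonzero finite positive measures $\mu,\mu'$ on $\Omega_s$,
\[
\dtv\big(\Pi_{s,t}(\mu),\Pi_{s,t}(\mu')\big)\leq\Theta_1(r).
\]

(iii) For every $n\geq1$ and every $r>0$, the constants $R(r)$ and $\Theta_1(r)$ are optimal.
\end{theo}

The second statement describes the principal Floquet bundle, with explicit constants.

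\begin{theo}\label{th:bundle}
Assume that $J=\R$ and $\diam\Omega_t\leq D$ for all $t$. There exist bounded positive functions $h_t,\varphi_t$ on $\Omega_t$ such that, for all $s<t$,
\[
h_s=M_{s,t}h_t,\qquad\varphi_t=\varphi_sM_{s,t},\qquad\int h_t\varphi_t=1 .
\]
Among positive solutions of the first (resp.\ second) equation, $h$ (resp.\ $\varphi$) is unique up to a constant factor. With $r=(t-s)/D^2$,
\begin{equation}\label{eq:IU}
\frac1{R(r)}\leq\frac{K_{s,t}(x,y)}{h_s(x)\varphi_t(y)}\leq R(r)\qquad\text{on }\Omega_s\times\Omega_t .
\end{equation}
Consequently, for every finite signed measure $\mu$ on $\Omega_s$,
\begin{equation}\label{eq:sep}
\big|\mu M_{s,t}-\mu(h_s)\varphi_t\big|\leq\big(R(r)-1\big)\,|\mu|(h_s)\,\varphi_t .
\end{equation}
If in addition $\mu(h_s)=0$, then
\begin{equation}\label{eq:sep2}
\int|\mu M_{s,t}|\,h_t\leq4\,\ee^{-3\pi^2(t-s)/D^2}\,|\mu|(h_s).
\end{equation}
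\end{theo}

Note that $R(r)-1\sim16\,\ee^{-3\pi^2r}$ as $r\to\infty$. Since \eqref{eq:sep} is pointwise, it gives exponential separation at the rate $3\pi^2/D^2$ in every $L^p$ norm. This rate is attained by the interval.

\subsubsection{Proof of Theorems \ref{th:bounded} and \ref{th:bundle}}

\begin{proof}[Proof of Theorem~\ref{th:bounded}]
We use the model $I_\tau=(-D/2,D/2)$, $\wV=0$. With $\alpha=\pi/2-\pi a/D$ and $\beta=\pi/2-\pi b/D$,
\[
k(a,b)=\frac2D\sum_{j\geq1}\omega^{j^2}\sin j\alpha\,\sin j\beta,\qquad k(-a,b)=\frac2D\sum_{j\geq1}(-1)^{j+1}\omega^{j^2}\sin j\alpha\,\sin j\beta .
\]
By the Karlin--McGregor formula \cite{KM}, $k(a,b)k(a',b')\geq k(a,b')k(a',b)$ whenever $a>a'$ and $b>b'$. For $a,b\geq0$, the ratio $k(a,b)/k(-a,b)=k(a,b)/k(a,-b)$ is therefore nondecreasing in each variable and at least $1$. Hence $\theta_{s,t}$ is the limit as $\alpha,\beta\to0$ of
\[
\frac{k(a,b)-k(-a,b)}{k(a,b)+k(-a,b)}=\frac{\sum_{j\ \mathrm{even}}\omega^{j^2}\sin j\alpha\,\sin j\beta}{\sum_{j\ \mathrm{odd}}\omega^{j^2}\sin j\alpha\,\sin j\beta}.
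\]
This limit is $\Theta(r)$, and (i) follows from Theorem~\ref{th:main}.

Since $k(a,b)\geq k(-a,b)$ for $a,b\geq0$, the right-hand side of \eqref{eq:TV} equals $\widetilde\Pi_{s,t}(\delta_a)(\operatorname{sgn})$. This quantity is nondecreasing in $a$, again by the Karlin--McGregor inequality. Now $\int_0^\pi\sin j\beta\,d\beta$ equals $2/j$ for odd $j$ and $0$ otherwise, while $\int_0^\pi\operatorname{sgn}(\pi/2-\beta)\sin j\beta\,d\beta$ equals $4/j$ for $j\equiv2\bmod4$ and $0$ otherwise. Letting $\alpha\to0$ gives the value $\Theta_1(r)$. This proves (ii) for Dirac masses. The general case follows because $\Pi_{s,t}(\mu)$ is a mixture of the measures $\Pi_{s,t}(\delta_x)$.

For (iii), take $V=0$ in the box $(-\ell/2,\ell/2)\times(-\eta,\eta)^{n-1}$ of diameter $D$. Its kernel is a product. For points on the first axis, the cross-ratios and the total variation distances are those of the interval of length $\ell$. By the computations above, their suprema are $R((t-s)/\ell^2)$ and $\Theta_1((t-s)/\ell^2)$. It remains to let $\eta\to0$, so that $\ell\to D$.
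\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bundle}]
As in \cite{CV,BCG}, we obtain the harmonic function as a limit of normalized masses. Fix $x_0\in\Omega_0$. For $T>\max(s,0)$, let
\[
h_s^T=\frac{M_{s,T}\1}{M_{0,T}\1(x_0)}.
\]
Take $0\leq s<t<\min(T,T')$. Since $h_s^T=M_{s,t}h_t^T$, inequality \eqref{eq:birk} shows that the supremum of $h_s^T/h_s^{T'}$ is at most $R(r)$ times its infimum. Moreover $M_{0,s}h_s^T(x_0)=1=M_{0,s}h_s^{T'}(x_0)$, so the infimum is at most $1$ and the supremum is at least $1$. Hence $|\log(h_s^T/h_s^{T'})|\leq\log R(r)$. The bound at time $0$ is transferred to $s<0$ by applying $M_{s,0}$. As $R(r)\to1$ when $r\to\infty$, the functions $\log h_s^T$ satisfy the uniform Cauchy criterion. The limit $h_s$ is positive and bounded, and $h_s=M_{s,t}h_t$.

If $h'$ is another positive solution, then \eqref{eq:birk} with $t\to\infty$ shows that $h'_s/h_s$ is constant on $\Omega_s$. The equation shows that this constant does not depend on $s$. The same arguments with time reversed give the existence and uniqueness of $\varphi$. The integral $\int h_t\varphi_t$ is finite and independent of $t$, and we normalize it to $1$.

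Integrating the inequality of Theorem~\ref{th:bounded} (i) against $\varphi_s(x')h_t(y')\,dx'dy'$ gives the upper bound in \eqref{eq:IU}. Exchanging $x$ and $x'$ before integrating gives the lower bound. Estimate \eqref{eq:sep} follows at once. Finally, consider the Markov kernel
\begin{equation}\label{eq:Markov}
P_{s,t}(x,dy)=\frac{K_{s,t}(x,y)h_t(y)}{h_s(x)}\,dy .
\end{equation}
By \eqref{eq:hopf}, any two of its rows are at distance at most $\Theta(r)$. It therefore contracts the norm of signed measures of zero mass by the factor $\Theta(r)$. Applying this to $h_s\mu$ gives \eqref{eq:sep2}.
\end{proof}

\subsection{Periodic and homogeneous semigroups}

We first obtain the analogue of \eqref{eq:gap} for the monodromy operator, which is not self-adjoint in general.

\begin{coro}\label{cor:floquet}
In the setting of Theorem~\ref{th:bundle}, assume that $\Omega_t$ and $V(t,\cdot)$ are $T$-periodic. Then $M_{0,T}h_0=\Lambda_1h_0$ for some $\Lambda_1>0$. If $M_{0,T}f=\Lambda f$ for a bounded complex function $f$ which is not a multiple of $h_0$, then
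\[
|\Lambda|\leq\Lambda_1\,\ee^{-3\pi^2T/D^2}.
\]
\end{coro}

\begin{proof}
By uniqueness, $h_{t+T}=\Lambda_1^{-1}h_t$ for some $\Lambda_1>0$, which is the first assertion. We may assume $\Lambda\neq0$. Then $w=f/h_0$ is bounded by \eqref{eq:IU}, and it is not constant. The kernel \eqref{eq:Markov} satisfies $P_{0,jT}w=(\Lambda/\Lambda_1)^jw$. By \eqref{eq:hopf}, it multiplies $\sup_{x,x'}|w(x)-w(x')|$ by a factor at most $\Theta(jT/D^2)$. Thus $|\Lambda/\Lambda_1|^j\leq4\,\ee^{-3\pi^2jT/D^2}$, and we let $j\to\infty$.
\end{proof}

Suppose now that $\Omega$ and $V$ do not depend on time. Then $K_t=K_{0,t}$ is the kernel of $\ee^{t(\Delta-V)}$ with Dirichlet condition. Let $\lambda_1<\lambda_2$ be the first two eigenvalues of $-\Delta+V$, and let $\phi>0$ be the ground state, normalized in $L^2$.

\begin{coro}\label{cor:hom}
Let $D=\diam\Omega<\infty$. For all $t>0$, all $x,y\in\Omega$ and every probability measure $\mu$ on $\Omega$,
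\[
\frac1{R(t/D^2)}\leq\frac{\ee^{\lambda_1t}K_t(x,y)}{\phi(x)\phi(y)}\leq R(t/D^2),\qquad
\dtv\Big(\Pi_{0,t}(\mu),\frac\phi{\int\phi}\Big)\leq\Theta_1(t/D^2).
\]
Moreover $\lambda_2-\lambda_1\geq3\pi^2/D^2$.
\end{coro}

\begin{proof}
Here $h_s=\ee^{\lambda_1s}\phi$ and $\varphi_t=\ee^{-\lambda_1t}\phi$, so the first estimate is \eqref{eq:IU}. The second one is Theorem~\ref{th:bounded} (ii) with $\mu'=\phi$. The eigenfunctions are bounded because the kernel is, and the last estimate follows from Corollary~\ref{cor:floquet}.
\end{proof}

The last inequality is the theorem of \cite{AC}, which was not used in the proof.

\begin{Rq}[Rotating drift]
Let $S$ be a skew-symmetric matrix, and consider $\Delta+Sx\cdot\nabla-V$ in a fixed convex domain $\Omega$ of diameter $D$. If $X$ is the diffusion with generator $\Delta+Sx\cdot\nabla$, then $\ee^{-tS}X_t$ is a Brownian motion. The Dirichlet kernel of this operator is therefore $K_{0,t}(x,\ee^{-tS}y)$, where $K$ is associated with $\Omega_t=\ee^{-tS}\Omega$ and $V(\ee^{tS}\,\cdot)$. So the bounds (i) and (ii) of Theorem~\ref{th:bounded} hold for it, whatever the size of $S$.
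\end{Rq}

\subsection{Growing domains}

When the diameter varies, Theorem~\ref{th:main} reduces the problem to a moving interval. For concave diameters the resulting bound is again explicit.

\begin{theo}\label{th:growing}
Assume that $\diam\Omega_\tau\leq D(\tau)$ on $[s,t]$, where $D$ is positive, concave and of class $C^2$. Then Theorem~\ref{th:bounded} (i) holds, with $\theta_{s,t}\leq\Theta(r)$, for
\[
r=\int_s^t\frac{d\tau}{D(\tau)^2}.
\]
In particular $\dtv(\Pi_{s,t}(\mu),\Pi_{s,t}(\mu'))\leq4\,\ee^{-3\pi^2r}$ for all nonzero finite positive measures $\mu,\mu'$ on $\Omega_s$. If $D$ is affine, then $\theta_{s,t}=\Theta(r)$.
\end{theo}

\begin{proof}
We use the classical change of variables which straightens the moving interval. Let $Z$ be the Brownian motion with generator $d^2/dz^2$, started from $a$ at time $s$. By It\^o's formula, the Girsanov density which gives it the drift $D'Z/D$ is
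\[
\Big(\frac{D(s)}{D(t)}\Big)^{1/2}\exp\bigg(\Big[\frac{D'Z^2}{4D}\Big]_s^t-\int_s^t\frac{D''Z^2}{4D}\,d\tau\bigg).
\]
Under the new measure, $\xi=Z/D$ is a Brownian motion with the same generator, run with the clock $\int_s^\tau D^{-2}$. Hence there are positive functions $c_1,c_2$ such that
\[
k_{s,t}(a,b)=c_1(a)\,c_2(b)\,\widehat K_{0,r}\Big(\frac a{D(s)},\frac b{D(t)}\Big),
\]
where $\widehat K$ is the kernel of the fixed interval $(-1/2,1/2)$ with potential $-D^3D''\xi^2/4$, read in the new clock. This identity holds for every $b$, since the kernels of these regular one-dimensional problems are continuous. The new potential is convex because $D''\leq0$, and it vanishes when $D$ is affine.

Now $(k_{s,t}(a,b)/k_{s,t}(-a,b))^2$ is a cross-ratio of $k_{s,t}$, and cross-ratios are not affected by $c_1$ and $c_2$. By Theorem~\ref{th:bounded} applied to $\widehat K$, it is at most $R(r)$, and its supremum is $R(r)$ in the affine case. We conclude with Theorem~\ref{th:main} and Corollary~\ref{cor:birk}.
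\end{proof}

For instance, if $\diam\Omega_t\leq c\sqrt t$ for $t\geq1$, then any two normalized solutions started at time $1$ are within distance $4\,t^{-3\pi^2/c^2}$ at time $t$.

\appendix

\section{Positivity and discretization of the kernel}\label{app:kernel}

Let $x\in\Omega_s$ and $y\in\Omega_t$. Since $\Q$ is open, each point of $\Omega_\tau$ belongs to $\Omega_{\tau'}$ for $\tau'$ close to $\tau$. Using a partition of unity on $[s,t]$ and the convexity of the sections, we can join $(s,x)$ to $(t,y)$ by a continuous path whose graph lies in $\Q$. A small closed tube around this graph is contained in $\Q$, and $V$ is bounded there. The bridge stays in the tube with positive probability, so $K_{s,t}(x,y)>0$.

We now prove \eqref{eq:conv}. With $Z$ the bridge in \eqref{eq:FK},
\[
K^N(x,y)=g_{t-s}(x-y)\,\E\prod_{j<N}w_j(Z_{t_j}).
\]
The product is bounded uniformly in $N$, because $V$ is bounded from below. It is thus enough to identify its almost sure limit. The path $Z$ is almost surely H\"older continuous with exponent $1/3$. For large $N$, its oscillation on each $J_j$ is therefore less than $\varepsilon=\delta^{1/4}$.

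Suppose first that $Z_\tau\notin\Omega_\tau$ for some $\tau$, say $\tau\in J_j$. Then $\rho_j(Z_{t_j})<\varepsilon$ for large $N$, and the product vanishes. Otherwise the graph of $Z$ is a compact subset of $\Q$, and it has a compact neighborhood in $\Q\cap([s,t]\times\R^n)$. For large $N$ all the cutoffs are then equal to $1$. Since $V$ is locally bounded and continuous in $x$, dominated convergence gives
\[
\sum_{j<N}\int_{J_j}V(\tau,Z_{t_j})\,d\tau\longrightarrow\int_s^tV(\tau,Z_\tau)\,d\tau .
\]
This proves that $K^N\to K$. The same argument applies to $k^N$.

\section{The variational formula}\label{app:control}

We prove Lemma~\ref{lem:control}. For $s<T$, the function $H=\log h_s$ is smooth and satisfies $\partial_sH+\Delta H+|\nabla H|^2=0$. Set $\kappa_s=\sqrt2\,(\nabla H(s,\xi_s)-\alpha_s/2)$. On $[0,\tau)$, It\^o's formula gives
\begin{equation}\label{eq:ito}
H(s,\xi_s)-H(0,\xi_0)-\frac1{\sqrt2}\int_0^s\alpha\cdot dN-\frac14\int_0^s|\alpha|^2=\int_0^s\kappa\cdot dN-\frac12\int_0^s|\kappa|^2 .
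\end{equation}

In case (i), $\xi$ and the stochastic integral of $\alpha$ converge at time $\tau$, and the latter has mean zero. The exponential of the right-hand side of \eqref{eq:ito} is a positive local martingale started from $1$. Since $(s,x)\mapsto h_s(x)$ is continuous on $[0,T]\times\R^d$, Fatou's lemma gives
\[
\E\bigg[\frac{h_\tau(\xi_\tau)}{h_0(\xi_0)}\exp\Big(-\frac1{\sqrt2}\int_0^\tau\alpha\cdot dN-\frac14\int_0^\tau|\alpha|^2\Big)\bigg]\leq1 .
\]
Jensen's inequality concludes.

In case (ii) we have $\kappa=0$. Choose stopping times $\tau_j\uparrow\tau$ such that $(s,\xi_s)$ stays in a compact subset of $[0,T)\times\R^d$ up to time $\tau_j$. Taking expectations in \eqref{eq:ito} gives
\[
\frac14\,\E\int_0^{\tau_j}|\alpha|^2\leq\log\|h\|_\infty-H(0,\xi_0).
\]
Hence $\E\int_0^\tau|\alpha|^2<\infty$. We can then let $s\uparrow\tau$ in \eqref{eq:ito} and take expectations, which gives the equality.

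\end{document}
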